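\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\bbox}{\hfill$\blacksquare$\bigbreak}
\newcommand{\step}[2]{\par\medskip\noindent(#1) {\em #2}\par\medskip\noindent}
\newcommand{\cl}[1]{\langle #1\rangle}

\title{Excluding a forest: a quasi-polynomial bound on chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every forest $F$, we prove that the graphs with no induced copy of $F$ have chromatic number at most quasi-polynomial in their clique number. This is a quantitative strengthening of the Gy\'arf\'as--Sumner conjecture.
\end{abstract}

\section{Introduction}

All our graphs are simple. A graph is {\em $F$-free} if none of its induced subgraphs is isomorphic to $F$. We write $\chi(G)$ and $\omega(G)$ for the chromatic number and clique number of $G$, and $\chi(X)$ for $\chi(G[X])$.

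Chudnovsky, Cook and Seymour~\cite{CCS} found the structure of the graphs that contain neither the fork (a tree with five vertices) nor its complement, and deduced that they satisfy $\chi\le 2\omega$. If only the fork is excluded, there is a quadratic bound~\cite{LSWY,LSWWZ}. Behind these results lies a general question: when does excluding a graph $F$ bound $\chi$ in terms of $\omega$, and how large is the bound? By a theorem of Erd\H{o}s~\cite{E}, $F$ has to be a forest, and Gy\'arf\'as~\cite{G75} and Sumner~\cite{Su} conjectured that every forest works. We prove that every forest gives a quasi-polynomial bound:

\begin{thm}\label{main}
For every forest $F$ there exists $c$ such that, for every integer $L\ge2$, every $F$-free graph $G$ with $\omega(G)\le 2^L$ satisfies $\chi(G)\le 2^{L^c}$.
\end{thm}

In the literature, the conjecture has been proved for paths~\cite{G87}, trees of radius two~\cite{KP}, subdivided stars~\cite{Sc} and a few other families; see~\cite{SS}. There are polynomial bounds for some small trees, including double stars~\cite{SSS3} and the five-vertex path~\cite{N}. Zhou, Huang and Zhou~\cite{ZHZ} recently gave a quasi-polynomial bound for all paths. For a general forest, the published bounds depend on the number $n$ of vertices even when $\omega$ is fixed: Nguyen, Scott and Seymour~\cite{NSS} obtained $n^{o(1)}$, and Bierbaumer and Buci\'c~\cite{BB} obtained a power of $\log n$ with exponent linear in $\omega$. We do not obtain a polynomial bound, or an explicit value of $c$.

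The proof has two parts. The first, in section 2, replaces the usual induction on $\omega$. It is an analogue for chromatic number of R\"odl's theorem~\cite{R}.

\begin{thm}\label{sparse}
For every tree $F$ with $t$ vertices there exists $c$ with the following property. If $G$ is non-null and $F$-free, $\omega(G)\le 2^L$ where $L\ge2$, and $Q\ge 4t2^L$, then there exists $X\subseteq V(G)$ with $\chi(X)\ge Q^{-L^c}\chi(G)$ such that $\chi(N(v)\cap X)\le \chi(X)/Q$ for all $v\in X$.
\end{thm}

The second part finds $F$ in such a set $X$. It repeatedly discards sets of small chromatic number and attaches boundedly many labels to each vertex, and we handle the bookkeeping by passing to an ultrapower (section 3). There we study ``free'' edges: roughly, edges whose ends have no information in common and cannot be dominated in advance. After preparations in sections 4--6, we show in section 7 that a counterexample has a free edge whose ends look alike. In section 8 we grow $F$ from that edge.

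Every forest is an induced subgraph of a tree, and \ref{main} is trivial for trees with at most two vertices. So we fix a tree $F$ with $t\ge3$ vertices, and assume by induction that \ref{main} holds for a tree $F'$ obtained from $F$ by deleting a leaf. Let $T_j$ be the rooted tree of height $j$ in which every vertex of depth less than $j$ has $t$ children; thus $T_t$ contains $F$. A {\em copy} always means an induced copy. The {\em body} of a rooted tree is its set of non-root vertices. A vertex {\em touches} a set if it belongs to it or has a neighbour in it, and two sets are {\em anticomplete} if no vertex of one touches the other. We write $N[C]$ for the set of vertices that touch $C$. We use Ramsey's theorem in this form: for fixed $k$, a graph with no stable set of size $k$ has order at most polynomial in its clique number.

\section{Sparse subgraphs}

In this section we prove \ref{sparse}. Let $G,L,Q$ be as there, and put $w=2^L$ and $\eta=1/(6t)$. A subset $X'$ of a nonempty set $X$ has {\em loss at most $a$ in $X$} if $\chi(X')\ge Q^{-a}\chi(X)$. If $X$ is a union of at most $Q$ sets, then one of them has loss at most one in $X$. A nonempty clique $C$ is {\em dense to} $U$ if every vertex of $U$ is adjacent to all but at most $\eta|C|$ vertices of $C$. Let $g_D(X)$ be the largest size of a clique in $X$ that is dense to a subset of $X$ with loss at most $D$, or zero if there is none.

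First we convert dense cliques into complete ones. Step (1) below is a device of Scott, Seymour and Spirkl~\cite{SSS4}, and step (2) is the greedy embedding of Erd\H{o}s and Hajnal~\cite{EH}.

\begin{thm}\label{complete}
Let $k=(t+2)^2$, $D\ge1$ and $g>0$. Suppose that $g_D(X')\ge g$ for every $X'$ with loss at most $kD$ in $X$. Then some clique in $X$ of size at least $\eta g$ is complete to a set with loss at most $kD$ in $X$.
\end{thm}
\Proof Suppose not. Call $U\subseteq X$ {\em large} if it has loss at most $kD-1$ in $X$. Every set with loss at most $kD$ contains an edge, and so $\chi(U)>Q$ for every large $U$.

\step{1}{If $U$ is large, then every clique of vertices $x\in X$ with $\chi(U\setminus N[x])<\chi(U)/Q$ has size less than $\eta g$.}
The common neighbours in $U$ of such a clique have chromatic number at least $\chi(U)-w\chi(U)/Q-w\ge\chi(U)/Q$. This proves (1).

\step{2}{If $U$ has loss at most $kD-t-1$ in $X$, there are sets $A,B$ with loss at most $t$ in $U$, such that $\chi(N[x]\cap B)\le2\chi(B)/Q$ for all $x\in A$.}
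Number the vertices of $F$ as $1,\ldots,t$, and start with $B_1=\cdots=B_t=U$. For $i=1,2,\ldots$, try to choose $x_i\in B_i$ such that, for all $l>i$, both $B_l\cap N(x_i)$ and $B_l\setminus N[x_i]$ have loss at most one in $B_l$. Replace $B_l$ by the first set if $il\in E(F)$, and by the second otherwise. Since $G$ is $F$-free, this fails for some $i$. There are fewer than $2t$ reasons for a vertex to fail, so some set $A$ with loss at most one in $B_i$ fails for a single reason. Now $A$ contains a clique of size at least $g$. By (1), the reason is that $B_l\cap N(x)$ has too much loss, and we take $B=B_l$. This proves (2).

\step{3}{Let $S$ be a rooted tree with at most $t$ vertices, whose root has degree $e$. Let $C\subseteq X$ be a clique of size at least $g$, dense to a set $U$ with loss at most $(t-|S|)(D+t+1)$ in $X$. Then all but at most $3e\eta|C|$ vertices of $C$ are roots of copies of $S$ with body in $U$.}
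We use induction on $|S|$; the case $e=0$ is trivial. If $e\ge2$, then $S$ is the union of two smaller rooted trees $S_1,S_2$ that share only their root. Take $A,B$ as in (2). For each $x\in C$, choose if possible a copy of $S_1$ with root $x$ and body in $A$. Delete from $B$ all vertices that touch any of these bodies. What remains has chromatic number at least $(1-2tw/Q)\chi(B)\ge\chi(B)/2$. Apply the inductive hypothesis to $S_1$ and $A$, and to $S_2$ and this remainder.

Now let $e=1$, and let $S'$ be the subtree rooted at the child of the root. Choose a clique $C'\subseteq U$ of size at least $g$, dense to a set $U'$ with loss at most $D$ in $U$. At most $2\eta|C|$ vertices of $C$ are nonadjacent to at least half of $C'$. By (1), $U'\setminus N[x]$ has loss at most one in $U'$ for all but $\eta|C|$ vertices $x\in C$. Let $x\in C$ avoid both exceptions. By induction, at least half the vertices of $C'$ are roots of copies of $S'$ with body in $U'\setminus N[x]$, and one of these roots is adjacent to $x$. This proves (3).

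\medskip
Applying (3) to $F$ will give a contradiction. Indeed $X$ contains a clique of size at least $g$ that is dense to a set with loss at most $D$. The proof of (3) is unchanged if all its losses are increased by $D$, since $D+(t-1)(D+t+1)\le kD-t-1$. So $G$ contains $F$. This proves \ref{complete}.\bbox

\noindent{\bf Proof of \ref{sparse}.}\ \ Put $a=24tk/\eta+2$, $D_0=8t+4$ and $D_{j+1}=8aLD_j$. Then $D_{t+1}\le L^c$ for some $c$ depending only on $t$. Suppose that no set with loss at most $D_{t+1}$ in $V(G)$ satisfies the theorem. Then $g_D(X)\ge1$ for all such sets $X$ and all $D\ge1$. Every set whose loss we bound below is of this kind.

Let $X_{t+1}=V(G)$. For $j=t,\ldots,0$ in turn, start from $X_{j+1}$, and as long as possible pass to a subset with loss at most $aD_j$ on which $g_{D_j}$ has at most half its current value. This stops after at most $L$ steps; call the final set $X_j$, and put $h_j=g_{D_j}(X_j)$. Let $P=X_0$. It has loss at most $D_j/4$ in $X_j$. From now on, loss is measured in $P$.

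\step{1}{For $0\le j\le t$, no clique in $P$ of size more than $h_j$ is dense to a set with loss at most $D_j/2$. Every set $X$ with loss at most $D_j$ contains a clique of size at least $12th_j$, complete to a subset of $X$ with loss at most $D_{j+1}/4-1$. Consequently $\eta h_{j+1}\ge h_j+1$ for $j<t$.}
The first assertion follows from the definition of $h_j$. For the second, apply \ref{complete} with $g=h_j/2$ a total of $24t/\eta$ times, each time inside the set produced by the previous application. All sets involved have loss at most $aD_j$ in $X_j$, so the hypothesis holds. The first two assertions give $h_{j+1}\ge12th_j$. This proves (1).

\medskip
For $0\le j\le t$ and $Z\subseteq P$ with $|Z|\le2t-j$, we define when $v\in P$ is {\em $(j,Z)$-good}. Every vertex is $(0,Z)$-good. For $j\ge1$, let $R_j(v,Z)$ be the set of neighbours of $v$ in $P\setminus N[Z]$ that are $(j-1,Z\cup\{v\})$-good. Then $v$ is $(j,Z)$-good if $R_j(v,Z)$ has loss at most $D_j/4+|Z|$.

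\step{2}{Let $v$ be $(j,Z)$-good, where $|Z|<2t-j$. If $C\subseteq P$ is a clique, and $v$ is $(j,Z\cup\{x\})$-good for no $x\in C$, then $|C|\le h_j$.}
We use induction, and may assume $j\ge1$. Delete from $R_j(v,Z)$ the sets $R_j(v,Z\cup\{x\})$ for $x\in C$. The remaining set $R$ has chromatic number at least half that of $R_j(v,Z)$, so it has loss at most $D_j/2$. If $y\in R$, and $x\in C$ is different from and nonadjacent to $y$, then $y$ is not $(j-1,Z\cup\{v,x\})$-good. By induction, $y$ is adjacent to all but at most $h_{j-1}+1\le\eta h_j$ vertices of $C$. Now (1) gives $|C|\le h_j$. This proves (2).

\step{3}{Some vertex is $(t,\emptyset)$-good.}
Otherwise, for some $j\ge1$, the set $X$ of vertices that are $(j-1,\emptyset)$-good and not $(j,\emptyset)$-good has loss at most one. By (1) there is a clique $C\subseteq X$ with $|C|>h_{j-1}$, complete to some $R\subseteq X$ with loss at most $D_j/4-1$. By (2), each vertex of $R$ belongs to $R_j(v,\emptyset)$ for some $v\in C$. So some $v\in C$ is $(j,\emptyset)$-good, a contradiction. This proves (3).

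\medskip
Root $F$, and embed it one vertex at a time, starting with the vertex given by (3). We maintain that, if $Z$ is the set embedded so far, each $u\in Z$ of depth $i$ is $(t-i,Z\setminus\{u\})$-good. To give $u$ a new child, choose by (1) a clique of size more than $th_t$ in $R_{t-i}(u,Z\setminus\{u\})$. By (2), one of its vertices preserves the condition at every member of $Z$; and that vertex satisfies the condition itself. Thus $G$ contains $F$, a contradiction. This proves \ref{sparse}.\bbox

\section{Passing to a limit}

Let $M$ be an ultrapower of the structure of hereditarily finite sets, by a nonprincipal ultrafilter on $\mathbb N$. We need two standard facts~\cite{CK}. First, every first-order theorem about finite objects holds in $M$. Second, $M$ is {\em saturated}: if every finite subset of a countable list of first-order conditions, with parameters in $M$, can be satisfied, then the whole list can. From now on graphs, numbers, functions and sets of vertices are elements of $M$. The words {\em standard} and {\em finite} refer to ordinary integers and ordinary finite sets.

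Fix an integer $L\ge2$ of $M$. A number is {\em small} if it is at most $2^{L^c}$ for some standard $c$, and a set is small if its cardinality is. Products of finitely many small numbers are small. Throughout, $G$ is an $F$-free graph in $M$ with $\omega(G)\le2^L$. To prove \ref{main} it suffices to show that $\chi(G)$ is always small, since counterexamples for $c=1,2,\ldots$ would define a pair $(G,L)$ for which it is not.

A {\em base} is a countable elementary submodel $K$ of $M$ containing $G$ and $L$. When a base is given, its elements are called {\em constant}; so we speak of constant vertices, sets and functions. A constant set may have non-constant members. The hereditarily finite sets have a definable well-ordering, so any definably closed subset of $M$ is an elementary submodel. For a vertex $v$, let $\cl v$ be the set of all values $f(v)$, where $f$ is a constant function. This is the definable closure of $K\cup\{v\}$. Consequently, if there exists an object satisfying a first-order condition with parameters in $\cl v$, then there is one in $\cl v$.

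A statement holds {\em near} a vertex, or near a finite set of vertices, if it holds throughout some constant set containing it. We say that:
\begin{itemize}
\item $u,v$ are {\em conjugate} if they belong to the same constant sets;
\item $u,v$ are {\em independent} if $\cl u\cap\cl v=K$;
\item $v$ is {\em rigid} if every element of $\cl v$ that belongs to a small constant set is constant;
\item $u$ is {\em tied to} $v$ if every constant set containing $v$ contains a constant neighbour of $u$;
\item an edge $ab$ is {\em free} if $a,b$ are rigid and independent, and neither is tied to $a$ or to $b$.
\end{itemize}
The ends of a free edge are not constant. If $v$ is rigid then so is every vertex in $\cl v$. By saturation, if $v'$ is conjugate to $v$, then every finite configuration containing $v$ has a counterpart containing $v'$, with the same first-order properties over $K$.

A {\em labelling} is a constant function $\mu$ that assigns to each vertex a set of at most $m$ {\em labels}, for some standard $m$. Distinct vertices $u,v$ are {\em $\mu$-apart} if $\mu(u)\cap\mu(v)=\emptyset$. We say $\mu$ is {\em pure at} $v$ if no label of $v$ is constant. The following observations will be used without further comment.
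\begin{itemize}
\item We can make $\mu$ pure at finitely many given vertices by deleting finitely many constants from all its values. This does not change $\mu$ near a vertex where it was already pure.
\item If $x$ is non-constant and independent of $v$, and $\mu$ is pure at $x$, then $x$ is $\mu$-apart from every vertex in $\cl v$.
\item If $u$ is tied to $v$, and $v$ is $\mu$-apart from finitely many given vertices, then every constant set containing $v$ contains a constant neighbour of $u$ that is $\mu$-apart from them. (Only their constant labels need be avoided.)
\end{itemize}

Let $\Sigma$ be a finite set of non-constant vertices and $n$ a standard integer. A set $Z$ of at most $n$ vertices is a {\em $(\Sigma,n)$-test for $v$} if each of its members is independent of $v$ and conjugate to a member of $\Sigma$.

\begin{thm}\label{compact}
Let $R$ be a constant relation such that $R(v,Z)$ holds whenever $v$ is conjugate to $a$ and $Z$ is a $(\Sigma,n)$-test for $v$. Then there is a labelling $\mu$, pure at $a$ and $\Sigma$, such that $R(v,Z)$ holds for all $v$ near $a$ and all sets $Z$ of at most $n$ vertices near $\Sigma$ that are $\mu$-apart from $v$.
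\end{thm}
\Proof Otherwise saturation gives $v,Z$ violating $R$, where $v$ is conjugate to $a$, and each $z\in Z$ is conjugate to a member of $\Sigma$ and $\mu$-apart from $v$ for all such $\mu$. If $f(v)=h(z)\notin K$ for some constant functions $f,h$, then the labelling $u\mapsto\{f(u),h(u)\}$, made pure, gives a contradiction. So $Z$ is a test for $v$, which is impossible. This proves \ref{compact}.\bbox

Let $x$ be non-constant. A vertex is {\em $x$-quiet} if it has no independent neighbour conjugate to $x$. By \ref{compact}, all vertices near an $x$-quiet vertex are $x$-quiet. A vertex is {\em $x$-live} if it is rigid and not $x$-quiet. An $x$-live vertex $q$ is {\em $x$-generic} if the following holds for every constant relation: if $q$ is related to no constant, then no $x$-live vertex near $q$ is related to a constant. In particular, a labelling that is pure at $q$ is then pure at all $x$-live vertices near $q$.

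\begin{thm}\label{generic}
Every constant set $X_0$ that contains an $x$-live vertex contains an $x$-generic vertex.
\end{thm}
\Proof List the constant relations as $R_1,R_2,\ldots$. If $R_i(v,k)$ holds for some $x$-live $v\in X_{i-1}$ and some constant $k$, choose such a $k$ and let $X_i=\{u\in X_{i-1}:R_i(u,k)\}$. Otherwise let $X_i=X_{i-1}$. Choose $q$ in all the $X_i$. For each constant set, some $X_i$ is included in it or in its complement. Hence every constant set containing $q$ contains an $x$-live vertex, and so $q$ is not $x$-quiet. If $f(q)$ lies in a small constant set, then every $X_i$ contains an $x$-live $v$ with $f(v)$ constant; so $f(q)$ is constant, by the step for the relation $f(v)=k$. Thus $q$ is $x$-live, and it is $x$-generic by construction. This proves \ref{generic}.\bbox

\section{Sparse families}

The inductive hypothesis for $F'$ gives a small number $Q_*$ such that:

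\begin{thm}\label{private}
If each vertex of $X$ has a neighbour outside $X$ that has no other neighbour in $X$, then $\chi(X)\le Q_*$.
\end{thm}
\Proof Every copy of $F'$ in $X$ would extend to a copy of $F$.\bbox

\begin{thm}\label{traces}
For every small $N$ there is a small $n$ such that, if $U$ is stable and $|U|\ge n$, then the proportion of $(t+1)$-subsets of $U$ of the form $N(y)\cap U$ is less than $1/N$. Moreover, the family of neighbourhoods in $G$ has small VC-dimension.
\end{thm}
\Proof Suppose the proportion is at least $1/N$. Then at least a proportion $1/(2N)$ of the $t$-subsets of $U$ extend to such a set in at least $(|U|-t)/(2N)$ ways. Choose $U'\subseteq U$, of a suitable small size $n'$, with at least the same proportion. If $n$ is large enough, we can extend these $t$-subsets of $U'$ by distinct vertices of $U\setminus U'$. By \ref{private}, some stable set of the corresponding vertices $y$ accounts for at least a proportion $1/(2NQ_*)$ of the $t$-subsets of $U'$.

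Let $r$ be a large standard integer. If $n'$ is large enough, repeated deletion leaves a nonempty subfamily of these $t$-sets in which each $(t-1)$-subset of a member lies in at least $r$ members. Given a member and an element of it, we can exchange its other elements, one at a time, to avoid any given set of fewer than $r-t$ elements. Hence we can embed $F$ greedily, with one colour class in $U'$ and the other among the vertices $y$, a contradiction.

Now let $S$ be shattered by neighbourhoods, and let $S_1$ consist of $\lfloor|S|/2\rfloor$ of its vertices. For each $s\in S_1$ there are more than $|S_1|$ vertices whose only neighbour in $S_1$ is $s$. So $\chi(S_1)\le Q_*$, and the first assertion shows that $S$ is small. This proves \ref{traces}.\bbox

We use the theorem of Haussler and Welzl~\cite{HW} that a set system with VC-dimension at most $d$ and fractional transversal number $\tau^*$ has a transversal of size $O(d\tau^*\log(2d\tau^*))$. Combining such a bound with linear programming duality, as we do next, is the method of Alon and Kleitman~\cite{AK}.

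\begin{thm}\label{family}
Let $h$ be standard, and let $\mathcal S$ be a family of nonempty subsets of $A\subseteq V(G)$, each with at most $h$ vertices and at most $h$ labels. Suppose that for every small $C\subseteq A$ and every small set $\Lambda$, some member of $\mathcal S$ is touched by no vertex of $C$ and has no label in $\Lambda$. Then for every small $N$ there are $N$ members, with pairwise disjoint label sets, such that each vertex of $A$ touches at most $t$ of them.
\end{thm}
\Proof To each member associate the set consisting of its labels and of the vertices in $A$ that touch it. By \ref{traces} this set system has small VC-dimension. It has no small transversal, so $\tau^*$ is not small. By duality there is a distribution on $\mathcal S$ under which each vertex of $A$ touches, and each label occurs, with probability at most $1/\tau^*$.

Sample $n$ members independently, where $n$ is small. By the union bound, we may assume that they are pairwise anticomplete and have disjoint label sets. We may also assume that whenever $t+1$ vertices from different members have a common neighbour in $A$, the first such neighbour touches no other member. Suppose that at least a proportion $N^{-t-1}$ of the $(t+1)$-sets of members are touched by a single vertex of $A$. Choosing one vertex at random from each member then contradicts \ref{traces}, if $n$ is large enough. So some $N$ of the members include no such $(t+1)$-set. This proves \ref{family}.\bbox

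\begin{thm}\label{untied}
Let $ab$ be a free edge. There is a constant set containing $a,b$ that contains no constant neighbour of $a$ or $b$, and no vertex tied to $a$ or $b$.
\end{thm}
\Proof Choose a constant set $A$ containing $a,b$ and no constant neighbour of either. In this proof, $P$ and $P'$ denote constant sets with $a,b\in P,P'\subseteq A$. By rigidity, $a,b\notin N[C]$ for every small constant $C\subseteq A$. If the result is false, we may assume that every $P$ contains a vertex tied to $a$. We prove the following by induction on $j$; the case $j=t$ is a contradiction.

\step{1}{If $u\in P$ is tied to $a$, and $C\subseteq A$ is small and constant, then $u$ is the root of a copy of $T_j$ whose body consists of constants in $P\setminus N[C]$.}
Assume this for $j$. Note that $u$ is not constant, since $a$ has no constant neighbour in $A$. We find the $t$ branches of $T_{j+1}$ one at a time, adding each to $C$. So it suffices to find a constant copy of $T_j$ in $P'=P\setminus N[C]$ in which $u$ is adjacent only to the root. This is clear if $j=0$.

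Let $j\ge1$. Say $z$ is {\em rich} if there are $2t$ pairwise anticomplete copies of $T_j$ in $P'$, whose roots are adjacent to $z$ and whose bodies are not touched by $z$, such that each vertex of $A$ touches at most $t$ of the bodies. Choose $u'\in P'$ tied to $a$, and let $z\in P'$ be a constant neighbour of $u'$. Consider the bodies of the copies of $T_j$ in $P'$ with root adjacent to $z$. By the inductive hypothesis for $u'$, no small constant subset of $A$ touches them all; and so no small subset does, since $K$ is elementary. Apply \ref{family}, with $N$ small but large enough. Each of the resulting copies touches at most $t|T_j|$ of the bodies. We can therefore keep a standard proportion of them, none touching the body of another, and with no body touched by $z$. Their roots are distinct, and Ramsey's theorem shows that $z$ is rich.

Thus the constant set of rich vertices meets every constant set containing $a$, and so it contains $a$. Hence $u$ has a constant rich neighbour $z\in P'$, and we may take its $2t$ copies to be constant. At least $t$ of them have bodies not touched by $u$. If $u$ is adjacent to one of their roots, we use that copy. Otherwise $z$ and these $t$ copies include a suitable copy with root $z$. This proves (1), and hence \ref{untied}.\bbox

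\section{Growing trees}

Let $a,b$ be non-constant vertices, possibly equal. In the next two definitions, $A\ni a$ and $B\ni b$ range over constant sets, and $\mu$ ranges over labellings pure at $a,b$. A tree with an ordered bipartition {\em occurs at $(a,b)$} if for all $A,B,\mu$ it has a copy with first class in $A$, second class in $B$, and vertices pairwise $\mu$-apart. A rooted tree, with its root in the first class, is {\em available at $(a,b)$} if for all $A,B,\mu$ it has such a copy with root $a$, in which all vertices of the body belong to $\cl a$ and are both $a$-quiet and $b$-quiet.

\begin{thm}\label{grow}
Suppose that every star rooted at a leaf is available at $(a,b)$, or that $a=b$ and the two-vertex tree is available. Then every finite tree occurs at $(a,b)$, with either order of its classes.
\end{thm}
\Proof The one-vertex tree occurs, and subtrees of trees that occur also occur. When $a=b$ the order of the classes is immaterial. So it suffices to show that if $S$ occurs and $R$ is available, then we may attach $R$ by its root to a vertex in the first class of $S$.

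Given $A,B,\mu$, take a copy of $R$ as in the definition. The constant functions that define it from $a$ give a copy $R(v)$ for all $v$ near $a$, with classes in $A,B$ and vertices pairwise $\mu$-apart. By \ref{compact} there is a labelling $\mu'$, pure at $a,b$, such that for $v$ near $a$, every vertex near $\{a,b\}$ that is $\mu'$-apart from $v$ is nonadjacent to, and $\mu$-apart from, the body of $R(v)$. Take a copy of $S$ for the labelling $\mu\cup\mu'$ and sufficiently small sets, and attach $R(v)$. This proves \ref{grow}.\bbox

The stars will come from the following packing argument.

\begin{thm}\label{pack}
Let $q,x$ be non-constant, with $q$ being $x$-generic. Let $X\ni q$ and $P\ni x$ be constant sets, let $\mu$ be pure at $q,x$, and let $k$ be standard. There is a constant set $Y_0\subseteq P$ such that $q$ has a $\mu$-apart neighbour in $Y_0$, and every rigid $y\in Y_0$ has $k$ neighbours in $X\cap\cl y$ that are $x$-quiet, and $\mu$-apart from each other and from $y$.
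\end{thm}
\Proof We may assume that $v\in\mu(v)$ for all $v$, and, by shrinking $X$, that $\mu$ is pure at every $x$-live vertex of $X$. Call a set of neighbours of $y$ a {\em fan at $y$} if they are $\mu$-apart from each other and from $y$. Choose a constant set $W\subseteq X$, maximal such that it includes no fan of size $k+1$ at a vertex of $P$.

Suppose that $v\in W$ has an independent neighbour $x'$ conjugate to $x$. Choose in $\cl{x'}$ a maximal fan at $x'$ within $W$. Then $v$ shares a label with $x'$ or with a member of the fan. This label belongs to $\cl v\cap\cl{x'}=K$. Hence $W$ contains no $x$-live vertex, and in particular $q\notin W$. Let $Y_0$ be the set of vertices in $P$ with a fan of size $k$ in $W$. By the maximality of $W$, $q$ has a $\mu$-apart neighbour in $Y_0$. If $y\in Y_0$ is rigid, its fan can be chosen in $\cl y$; its members are then rigid, and hence $x$-quiet. This proves \ref{pack}.\bbox

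For our inductions we need a variant of apartness that makes no reference to purity. Given a pair of labellings $(\lambda,\lambda^*)$, a set of vertices is {\em compatible} if $\lambda(u)\cap\lambda^*(v)=\emptyset$ for all $u,v$ in it, including $u=v$. A constant set $P$ and a labelling $\mu$ form a {\em safe pair} if $v\in\mu(v)$ for all $v\in P$, and all single vertices and all $\mu$-apart pairs in $P$ are compatible. Safety is preserved when we shrink $P$ or enlarge $\mu$.

\begin{thm}\label{safe}
If $a,b$ are non-constant and $\{a,b\}$ is compatible, there is a safe pair $(P,\mu)$ with $a,b\in P$ and with $\mu$ pure at $a,b$.
\end{thm}
\Proof Let $C$ be the set of constant labels of $a,b$ under $\lambda,\lambda^*$. Put $\mu(v)=(\{v\}\cup\lambda(v)\cup\lambda^*(v))\setminus C$. Let $P$ be the set of compatible vertices $v\notin C$ for which $(\lambda(v)\cap C,\lambda^*(v)\cap C)$ is the same as for $a$ or for $b$.\bbox

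\begin{thm}\label{cover}
Let $(P,\mu)$ be safe, let $Y_0,B\subseteq P$ be constant, and let $x\in B$ have a $\mu$-apart neighbour in $Y_0$. There are a constant set $Y\subseteq Y_0$ containing a $\mu$-apart neighbour of $x$ in $\cl x$, a constant function $\pi:Y\to B$, and a new pair of labellings, with the following properties.
\begin{itemize}
\item Every vertex of $P$ is compatible for the new pair. So is $\{y,v\}$, whenever $y\in Y$, and $v\in P\setminus Y$ is $\mu$-apart from $y$ and $\pi(y)$.
\item Let $D\subseteq P$ be compatible for the new pair, and let $y\in D\cap Y$. Then $D\cup\{\pi(y)\}$ is compatible for the old pair, $\pi(y)$ is $\mu$-apart from all vertices of $D$, and $y$ is its only neighbour in $D\cap Y$.
\end{itemize}
\end{thm}
\Proof Choose $Y\subseteq Y_0$ constant and minimal such that every vertex of $B$ with a $\mu$-apart neighbour in $Y_0$ has one in $Y$. For each $y\in Y$ there exists $\pi(y)\in B$ whose only $\mu$-apart neighbour in $Y$ is $y$. The new pair is
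$$(\lambda(v)\cup\lambda(\pi(v)))\sqcup\mu(v),\qquad(\lambda^*(v)\cup\lambda^*(\pi(v)))\sqcup\mu(\pi(v)).$$
Here $\sqcup$ means that the labels on its two sides are tagged differently, and the terms involving $\pi$ are omitted when $v\notin Y$. Both properties are immediate.\bbox

\section{Edges between two stable sets}

The next result eliminates free edges in a graph that is bipartite, or behaves like one.

\begin{thm}\label{bip}
Let $C$ be a constant set such that every rigid $v\in C$ is $v$-quiet and is not tied to itself. Then no free edge has both ends in $C$.
\end{thm}
\Proof (A constant vertex $v$ counts as $v$-quiet.) We prove the following by induction on $|S|$; taking $S=F$ gives the result.

\step{1}{Let $ab$ be a free edge, and let $A\ni a$ and $B\ni b$ be constant subsets of $C$. For every pair of labellings for which $\{a,b\}$ is compatible, every finite tree $S$ with an ordered bipartition has a compatible copy with classes in $A,B$ respectively.}
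Suppose not. By symmetry, $S$ has a leaf $\ell$ in the class intended for $B$. By \ref{untied} and \ref{safe}, we may shrink $A,B$ so that $A\cup B$ is as in \ref{untied}, and $(A\cup B,\mu)$ is safe for some $\mu$ pure at $a,b$. By \ref{generic}, $B$ contains an $a$-generic vertex. With an independent neighbour conjugate to $a$, it forms a compatible free edge. We may therefore assume that $b$ is $a$-generic, and make the same choices again. Since $a,b$ are not conjugate, we may assume that $A\cap B=\emptyset$. By \ref{compact}, we may also assume that no two $\mu$-apart vertices of $A$ are adjacent, and the same for $B$.

We claim that every star rooted at a leaf is available at $(b,a)$. Our assumptions persist when we shrink $A,B$ and enlarge $\mu$, so it is enough to find the star for these $A,B,\mu$. Apply \ref{pack} to $b,a$, with $k$ large, to obtain $Y_0\subseteq A$. Then \ref{cover} gives $Y,\pi$ and a $\mu$-apart neighbour $y\in Y\cap\cl b$ of $b$. All but boundedly many of the $k$ neighbours of $y$ given by \ref{pack} are $\mu$-apart from $b$, and with $b,y$ they induce a star. These neighbours are $a$-quiet. They are also $b$-quiet, and $y$ is $a$-quiet, because there are no edges between $\mu$-apart vertices within $B$ or within $A$.

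It remains to show that $y$ is $b$-quiet. Suppose it has an independent neighbour $x$ conjugate to $b$. Then $yx$ is free, by our choice of $A\cup B$, and it is compatible for the new pair of labellings. By induction there is a copy of $S\setminus\ell$ with classes in $Y,B$, compatible for the new pair. Let $y'$ be the vertex of this copy to which $\ell$ should be attached. By \ref{cover}, adding $\pi(y')$ gives a compatible copy of $S$, a contradiction.

This proves the claim. By \ref{grow}, $S$ occurs with either order, and since $(A\cup B,\mu)$ is safe, it has a compatible copy as required. This proves (1), and hence \ref{bip}.\bbox

Taking $C$ to be the union of two stable sets, we deduce:

\begin{thm}\label{stable}
Let $u,v$ be rigid, each belonging to a constant stable set, with $v$ non-constant. If neither is tied to the other, then $u$ is $v$-quiet.
\end{thm}

\section{Finding a free edge}

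In this section we will prove:

\begin{thm}\label{getedge}
If $\chi(G)$ is not small, then for every $e\in M$ there is a base containing $e$, over which $G$ has a free edge with conjugate ends.
\end{thm}

We begin by choosing a vertex that is typical for chromatic number. This is the only use of \ref{sparse}.

\begin{thm}\label{typical}
If $\chi(G)$ is not small and $e\in M$, there are a base containing $e$ and a rigid vertex $p$, not tied to itself, with two adjacent conjugates. Moreover, if $f$ is a constant function and $f(p)$ is not constant, then every constant set containing $p$ has a subset whose chromatic number is not small, on which $f$ is a proper colouring.
\end{thm}
\Proof There is a nonstandard $N$ with $\chi(G)\ge2^{L^N}$. For standard $i$, let $Q_i=2^{L^{N_i}}$, where $N_i=\lfloor N/2^{i+1}\rfloor$. No $Q_i$ is small, and $Q_i\ge Q_{i+1}^3$. By \ref{sparse} there exists $X_0$ with $\chi(X_0)\ge Q_0$ and $\chi(N(v)\cap X_0)\le\chi(X_0)/Q_0$ for all $v\in X_0$. Take a base containing $e,N,X_0$, and list the constant functions on $V(G)$ as $f_1,f_2,\ldots$. If some fibre of $f_i$ in $X_{i-1}$ has chromatic number at least $\chi(X_{i-1})/Q_i$, let $X_i$ be a constant such fibre. Otherwise let $X_i=X_{i-1}$. Then $\chi(X_j)\ge\chi(X_i)/Q_{i+1}^2$ for all $j\ge i$.

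Each $X_i$ contains an edge, so some edge has both ends in every $X_i$; let $p$ be one end. Each $f_i$ with small range takes a single value on $X_i$. Hence the two ends are conjugate, $p$ is rigid, and every constant set containing $p$ includes some $X_j$. Since $\chi(X_j)>\chi(X_0)/Q_0$, there is no constant neighbour of $p$ in $X_0$.

Finally, let $f_i(p)$ be non-constant. Colour each fibre of $f_i$ in $X_i$ with the same set of at most $\chi(X_i)/Q_i$ colours. For every $j\ge i$, the vertices of some colour in $X_j$ have chromatic number at least $Q_i/Q_{i+1}^2$, and $f_i$ colours them properly. This proves \ref{typical}.\bbox

Given $p$, an {\em arc} is an ordered pair of adjacent conjugates of $p$. A constant function $f$ is {\em local} if there is a constant set $P\ni p$ such that, for each $x\in P$, $f$ takes a small number of values on $N(x)\cap P$.

\begin{thm}\label{source}
If there is an arc, then there is an arc $(a,b)$ such that every constant function $f$ with $f(a)\in\cl b$ is local.
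\end{thm}
\Proof Say $f$ is {\em known} along an arc $(x,y)$ if $f(y)$ belongs to a small set in $\cl x$. By saturation, every non-local function is unknown along some arc. Moreover, this arc can be chosen with its set of known functions minimal: go through the constant functions in turn, requiring each to be unknown if that is consistent with the earlier requirements.

Suppose the result is false. Then there are non-local functions $f_0,\ldots,f_t$, constant functions $h_1,\ldots,h_t$, and minimal arcs $(a_i,b_i)$ for $1\le i\le t$, such that $f_{i-1}$ is unknown along $(a_i,b_i)$ and $f_i(a_i)=h_i(b_i)$. Since $h_i$ is known along $(a_i,b_i)$, minimality and saturation give the following. There are finite sets $\Gamma_i\ni f_{i-1}$ of functions unknown along $(a_i,b_i)$, a constant set $P_0\ni p$, and a constant function $\Lambda$ whose values are small sets, such that:

\step{1}{If $x,y\in P_0$ are adjacent or equal, then for each $i$, either $h_i(y)\in\Lambda(x)$ or $\Gamma_i(y)\cap\Lambda(x)\ne\emptyset$; and $\Gamma_i(x)\subseteq\Lambda(x)$.}
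Here $\Gamma_i(y)=\{f(y):f\in\Gamma_i\}$. Let $N$ be small, and let $P\ni p$ be constant. Then $a_i$ has $N$ neighbours $y\in P$ with $h_i(y)=f_i(a_i)$ and with the sets $\Gamma_i(y)$ pairwise disjoint. For otherwise a maximal such family, chosen in $\cl{a_i}$, shows that some member of $\Gamma_i$ is known. Hence there are constant sets $P_0\supseteq P_1\supseteq\cdots\supseteq P_t\ni p$ such that each $x\in P_i$ has a list of $N$ neighbours $y\in P_{i-1}$, with $h_i(y)=f_i(x)$ and with the sets $\Gamma_i(y)$ pairwise disjoint.

Choose a small $D$ such that every $D$ vertices include a stable set of size $t$. Start with a root in $P_t$, at level $t$, and let each node at level $i\ge1$ choose $D$ children at level $i-1$, independently at random from its list. Let $x$ be a node at level $i$ and $y$ a child of it. Let $x'$ be a node at level at least $i-1$ that is neither $x$ nor a child of $x$; so $i<t$. Then $x'$ is a descendant of neither $x$ nor $y$. Thus each of the events $\Gamma_i(y)\cap\Lambda(x')\ne\emptyset$ and $f_i(x)\in\Lambda(x')$ has probability at most $\max|\Lambda|/N$, the second because $f_i\in\Gamma_{i+1}$. For $N$ large enough, (1) shows that with positive probability all nodes are distinct and the only extra edges join siblings. By the choice of $D$, $G$ contains $T_t$, a contradiction. This proves \ref{source}.\bbox

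\begin{thm}\label{localcase}
The statement \ref{getedge} holds if $G$ has a proper colouring $c$ that takes a small number of values on each neighbourhood.
\end{thm}
\Proof Suppose not. Take a base $K$ containing $e,c$, and $p$ as in \ref{typical}. Unless we say otherwise, all notions refer to $K$. For an arc $(a,b)$, the set $K_{ab}=\cl a\cap\cl b$ is also a base.

\step{1}{For every arc $(a,b)$, one of $a,b$ is tied to the other over $K_{ab}$.}
Over $K_{ab}$ the vertices $a,b$ are independent. They are rigid as well: if an element of $\cl a$ lies in a small set belonging to $K_{ab}$, then its position in that set is a small number in $\cl a$, and so belongs to $K$. Since neighbourhoods have small chromatic number, over any base a rigid vertex with a constant neighbour lies in a constant stable set. So no rigid vertex is tied to itself. As we assume there is no free edge with conjugate ends, \ref{bip} applies over $K_{ab}$ with $C=V(G)$, and $ab$ is not free. This proves (1).

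\medskip
In particular, for each arc $(a,b)$, some vertex in $K_{ab}$ is adjacent to $a$ or $b$. By saturation there are finitely many constant functions $f_1,\ldots,f_m$ and a constant set $P_0\ni p$ such that each edge in $P_0$ can be written $uv$, where $f_i(u)=f_j(v)\in N(u)$ for some $i,j$. Call $i$ {\em primary} if $f_i(p)\in N(p)$. By shrinking $P_0$, we may assume that for $v\in P_0$ we have $f_i(v)\in N(v)$ exactly when $i$ is primary. Colour every neighbourhood with a small number of colours. The colour of $p$ in $N(f_i(p))$ is constant, so we may also assume that each primary $f_i$ colours $P_0$ properly.

The {\em direction} of a pair $(u,v)$ records, for each $f\in\{c,f_1,\ldots,f_m\}$, whether $f(u)$ is less than, equal to or greater than $f(v)$ in the definable ordering of $M$. Let $(a,b)$ be as in \ref{source}, and write $\{a,b\}=\{u,u'\}$, where $u$ is tied to $u'$ over $K_{ab}$. There are finitely many directions, so there is a direction $\delta$ such that:

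\step{2}{Every set in $K_{ab}$ containing $u'$ contains a neighbour $z\in K_{ab}$ of $u$ such that $(z,u)$ has direction $\delta$.}
Fix a standard $D$. A {\em $0$-tree} is an edge with direction $\delta$, rooted at its first end. A {\em $(j+1)$-tree} consists of $D$ pairwise anticomplete $j$-trees and a new root, joined to each of their roots by an edge with direction $\delta$. The new root may have other neighbours in these trees. Note that $c$ is strictly monotone along each root-to-leaf path.

\step{3}{For every standard $j$ and every constant set $P\ni p$, $p$ is the root of a $j$-tree in $P$.}
It suffices to show that every such $P$ contains a $j$-tree, for we can then apply this to the set of vertices of $P$ that are not roots. For $j=0$ it follows from (2). Assume (3) for $j$, and suppose $P$ contains no $(j+1)$-tree. Choose $z_0\in P$ as in (2). Then $z_0=g(a)$ for some local $g$. So there is a constant set $P'$ with $p\in P'\subseteq P$, such that $\phi=(c,g)$ takes a small number of values on each closed neighbourhood of $G[P']$.

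For $z\in P$, consider the $j$-trees in $P'$ whose root $v$ is adjacent to $z$, with $(z,v)$ of direction $\delta$. Take a maximal family of them whose bodies have pairwise disjoint images under $\phi$. Each of these trees touches a small number of the bodies. If the family is not small, Ramsey's theorem gives $D$ of them pairwise anticomplete, and hence a $(j+1)$-tree. So there is a small set $H(z)$, where $H$ is a constant function, that meets the image of the body of every such tree.

Form a digraph on the values of $\phi$, joining each value $(\gamma,z)$ with $z\in P$ to all other values in $H(z)$. It has small outdegree, and so has a constant proper colouring with a small number of colours. By rigidity, $\phi(v)$ has the same colour for all $v$ in some constant set $P''$ with $p\in P''\subseteq P'$. By induction $u$ is the root of a $j$-tree in $P''$, and some $y$ in its body has $\phi(y)\in H(z_0)$. If $u=a$, let $a'=a$. If $u=b$, use (2) to choose $a'\in P''$ with $g(a')=z_0$, adjacent to $u$, with $(a',u)$ of direction $\delta$. In either case $c(a')\ne c(y)$, so $\phi(a')$ and $\phi(y)$ are adjacent in the digraph and have the same colour. This is impossible, and proves (3).

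\medskip
Take an $r$-tree in $P_0$, where $r$ is standard and large in terms of $m,t$, and $D$ is large in terms of $r$. All its extra edges join ancestors to descendants. By the pigeonhole principle, working from the leaves upwards, we can reduce $D$ to $t$ and arrange that all root-to-leaf paths have the same pattern of extra edges.

On such a path, each $f_j$ is injective or takes a single value. At most $m^2$ of its vertices have a primary value equal to one of these single values. Every other vertex has at most $m^2$ neighbours among the other such vertices of the path. So the path has a long segment that induces a graph of maximum degree at most $m^2$. Shortest increasing paths from the first vertex of this segment are induced, and one of them has length $t$; let its vertices have depths $d_0<\cdots<d_t\le r$. Start with a vertex of depth $d_0$, and for each chosen vertex of depth $d_i$, choose a descendant of depth $d_{i+1}$ through each of its children. This gives a copy of $T_t$, a contradiction, and proves \ref{localcase}.\bbox

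\noindent{\bf Proof of \ref{getedge}.}\ \ Take $p$ as in \ref{typical}, and $(a,b)$ as in \ref{source}. If $a,b$ are independent, then $ab$ is free and we are done. Otherwise $f(p)$ is non-constant for some local $f$. By \ref{typical}, $G$ has an induced subgraph to which \ref{localcase} applies, with $c=f$. Apply it with $(e,G)$ in place of $e$. This proves \ref{getedge}.\bbox

\section{The main proof}

We now prove a strengthening of \ref{main} that is suited to induction.

\begin{thm}\label{strong}
Let $S$ be a finite tree. Let $\lambda,\lambda^*$ assign to each vertex of $G$ a set of at most $m$ labels, where $m$ is standard. If every vertex is compatible and no copy of $S$ is compatible, then $\chi(G)$ is small.
\end{thm}
\Proof We use induction on $|S|$, for all $G$ and $m$ at once; the case $|S|=1$ is trivial. Suppose that $\chi(G)$ is not small. By \ref{getedge}, over some base containing $\lambda,\lambda^*$ there is a free edge with conjugate ends. Let $p$ be one end. {\em Quiet}, {\em live} and {\em generic} will refer to $p$.

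By \ref{safe}, $S$ does not occur at $(p,p)$, and so by \ref{grow} the two-vertex tree is not available. Hence there is a safe pair $(P_0,\mu_0)$, with $p\in P_0$ and $\mu_0$ pure at $p$, such that every $\mu_0$-apart neighbour of $p$ in $P_0\cap\cl p$ is live. By \ref{untied}, we may assume that $P_0$ contains no constant neighbour of $p$ and no vertex tied to $p$. A {\em thin} set is a constant stable subset of $P_0$, and a {\em stem} is a live vertex that belongs to a thin set.

\step{1}{Let $(P,\mu)$ be safe, where $P\subseteq P_0$. If a rigid vertex $x\in P$ has a $\mu$-apart neighbour in a constant set $Y_0\subseteq P$, then it has one in $\cl x$ that belongs to a thin subset of $Y_0$. Consequently, every constant subset of $P_0$ containing a live vertex has a thin subset containing a generic vertex.}
Take $Y$ as in \ref{cover}, with $B=P$. Let $S'$ be obtained from $S$ by deleting a leaf. No copy of $S'$ in $Y$ is compatible for the new pair, so $\chi(Y)$ is small by induction. In a constant optimal colouring of $Y$, every vertex of $Y\cap\cl x$ has a constant colour. This gives the first assertion. For the second, apply the first to $(P_0,\mu_0)$ and $p$, and then use \ref{generic}. This proves (1).

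\step{2}{For each stem $\sigma$ there is a constant set $P_\sigma\ni p$ that contains no constant neighbour of $\sigma$ and no vertex tied to $\sigma$. Every rigid vertex in a thin subset of $P_\sigma$ is $\sigma$-quiet.}
Since $\sigma$ forms a free edge with a conjugate of $p$, this follows from \ref{untied} and \ref{stable}.

\step{3}{Let $q$ be generic and belong to a thin set $X$. Let $P\ni p$ be constant, let $\mu$ be pure at $p,q$, and let $k$ be standard. Then some stem $y\in P$ has $k$ quiet neighbours in $X\cap\cl y$ that are pairwise $\mu$-apart.}
Suppose not; this persists when we shrink $X,P$ and enlarge $\mu,k$. Replacing $p$ by a conjugate, we may assume that $p,q$ are independent, and so $\{p,q\}$ is compatible. Hence we may assume that $(X\cup P,\mu)$ is safe and $P\subseteq P_0\cap P_q$. By \ref{pack} and (1), $q$ has a $\mu$-apart neighbour $y\in\cl q$, in a thin subset of $P$, with $k$ neighbours as in \ref{pack}. Now $y$ is quiet by our supposition, and $q$-quiet by (2). Its $k$ neighbours are quiet, and $q$-quiet because $X$ is stable, and all but boundedly many are $\mu$-apart from $q$. So every star rooted at a leaf is available at $(q,p)$. By \ref{grow}, $S$ has a compatible copy, a contradiction. This proves (3).

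\medskip
Let $\Sigma$ consist of $p$ and finitely many stems, let $P$ be constant with $p\in P\subseteq P_0$, and let $n$ be standard. A vertex $y$ is a {\em $j$-cone for $(\Sigma,P,n)$} if $\cl y$ contains a finite list of copies of $T_j$ in $P$, rooted at $y$, such that every $(\Sigma,n)$-test for $y$ is anticomplete to the body of one of them. By \ref{compact}, all vertices near a $j$-cone are $j$-cones. So by (1), if there is a live $j$-cone then there is one that is a generic stem.

We will show that there is a live $j$-cone for all $j$ and all $(\Sigma,P,n)$. For $j=t$ this is the desired contradiction, and for $j=0$ we can take $p$. So assume the assertion for $j$, and suppose that there is no live $(j+1)$-cone for $(\Sigma,P,n)$. We may assume that $P\subseteq P_\sigma$ for every stem $\sigma\in\Sigma$. Call a vertex {\em harmless} if it is $\sigma$-quiet for all $\sigma\in\Sigma$. Every constant vertex in $P$ is harmless, and by (2) so is every rigid quiet vertex in a thin subset of $P$. Let $s=t^3+t$.

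\step{4}{There are thin sets $Y_1,\ldots,Y_s\subseteq P$, constant sets $U\supseteq\Sigma$ and $P^*$ with $p\in P^*\subseteq P\cap U$, constant functions $c_i:P^*\to Y_i$, and a labelling $\nu$ pure at $\Sigma$, with the following properties.}
\vspace{-\baselineskip}
\begin{itemize}\em
\item Let $y_i\in Y_i\;(i\in I)$ be pairwise $\nu$-apart, where $I\subseteq\{1,\ldots,s\}$. Let $Z\subseteq U$ consist of at most $n+t^3$ vertices that are $\nu$-apart from them. Then there are pairwise anticomplete copies of $T_j$ in $P$, rooted at the $y_i$, with bodies anticomplete to $Z$. The copy at $y_i$ comes from a fixed finite list in $\cl{y_i}$.
\item If $y\in Y_i$ is live, then $\nu$ is pure at $y$, and $y$ has no constant neighbour in $P^*$.
\item For $x\in P^*$, each $c_i(x)$ is adjacent to $x$, and $x,c_1(x),\ldots,c_s(x)$ are pairwise $\nu$-apart.
\end{itemize}
Let $n'=n+t^3+s|T_j|$. For $i=1,\ldots,s$ in turn, choose a generic stem $a_i$ that is a $j$-cone for $(\Sigma_i,P^i,n')$, where $\Sigma_i=\Sigma\cup\{a_1,\ldots,a_{i-1}\}$ and
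$$P^i=P\cap\bigcap_{h<i}(U_h\cap P_{a_h}).$$
By \ref{compact} we obtain a labelling $\mu_i$ pure at $a_i$, a thin set $Y_i\subseteq P^i$ containing $a_i$, and a constant set $U_i\supseteq\Sigma_i$. They are such that for $y\in Y_i$, any $n'$ vertices of $U_i$ that are $\mu_i$-apart from $y$ are anticomplete to the body of one of the copies listed at $y$. Let $U=\bigcap U_i$, and shrink each $Y_i$ so that it is included in $U_h$ for all $h\ne i$.

By (2), independent conjugates of distinct $a_i,a_h$ are nonadjacent. So by \ref{compact}, after shrinking $U$ and the $Y_i$ further, there is a labelling $\nu$, pure at $\Sigma$ and at every $a_i$, with the following properties. If $y\in Y_i$ is $\nu$-apart from $x\in U$, then it is $\mu_i$-apart from $x$. If $y\in Y_i$ is $\nu$-apart from $x\in Y_h$, where $h\ne i$, then it is nonadjacent to $x$, and $\mu_i$-apart from all vertices of the copies listed at $x$. For the first bullet, we now choose the copies in decreasing order of $i$, each with body anticomplete to $Z$, to the other roots and to the copies already chosen.

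No $a_i$ is tied to $p$, so we can choose $P^*$ containing no constant neighbour of any $a_i$. Since the $a_i$ are generic, the second bullet holds after shrinking the $Y_i$ again. Finally, $p$ has an independent neighbour conjugate to $a_i$, and this is $\nu$-apart from every vertex in $\cl p$. So we can choose $c_1(p),\ldots,c_s(p)\in\cl p$ in turn as in the third bullet, and then shrink $P^*$. This proves (4).

\medskip
A {\em frame} is an induced rooted tree of height one, two or three, in which every non-leaf vertex belongs to $P^*$ and has $t$ children, the leaves belong to sets $Y_i$ with distinct indices, and each leaf is $\nu$-apart from all other vertices of the tree.

\step{5}{There is no live $y$ such that $\cl y$ contains a finite list of frames rooted at $y$, with every $(\Sigma,n)$-test for $y$ anticomplete to the body of one of them.}
A test $Z$ is included in $U$, and its members are $\nu$-apart from all vertices in $\cl y$. Apply the first bullet of (4) to the leaves of the appropriate frame, and to $Z$ together with its non-leaf vertices. The frame extends to an induced tree that includes a copy of $T_{j+1}$ rooted at $y$. Thus $y$ would be a $(j+1)$-cone. This proves (5).

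\step{6}{Let $y\in P^*$ be a stem. There is a set $I$ of $t^3$ indices such that, for $i\in I$, $c_i(y)$ is live and $y$ is not tied to it. There are also a thin set $X\subseteq P^*$ containing $y$, and a labelling $\mu$ pure at $y,p$, such that for all $\mu$-apart $z,z'\in X$ and all $i,h\in I$, the vertex $c_i(z)$ is nonadjacent to $z'$, and $\nu$-apart from $z'$ and $c_h(z')$.}
Suppose that for $t$ indices $i$, either $c_i(y)$ is quiet or $y$ is tied to $c_i(y)$. Replace each vertex of the second kind in turn by a constant neighbour of $y$ in $Y_i$, preserving $\nu$-apartness. We obtain a frame in $\cl y$ with harmless body, contrary to (5). So $I$ exists. For $i\in I$, $c_i(y)$ is not tied to $y$, by (4), and hence it is $y$-quiet by \ref{stable}. Also $\nu$ is pure at $c_i(y)$. Thus the last assertion holds for independent conjugates $z,z'$ of $y$, and \ref{compact} applies. This proves (6).

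\medskip
Let $m'$ be a standard integer greater than every $|\nu(v)|$. In the notation of (6), suppose that $u\in P^*$ has $t$ pairwise $\mu$-apart neighbours $z\in X$, and is $\nu$-apart from all the corresponding vertices $c_i(z)\;(i\in I)$. Given any $t^2$ indices from $I$, we {\em build a frame at $u$} as follows. Allot $t$ of the indices to each $z$. If $u$ is adjacent to $c_i(z)$ for an index allotted to $z$, use one such $c_i(z)$ as a child of $u$. Otherwise use $z$ as a child of $u$, with these $t$ vertices $c_i(z)$ as its children.

\step{7}{With $X,\mu$ as in (6), no live vertex $u\in P^*$ has $t+m'$ constant neighbours in $X$ that are pairwise $\mu$-apart.}
After discarding at most $m'$ of them, we could build a frame at $u$ with constant body, contrary to (5). This proves (7).

\step{8}{Let $y\in P^*$ be a stem, and let $u$ be a quiet vertex in a thin subset of $P^*$. If $u$ is tied to $y$, then $y$ is tied to $u$.}
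Suppose not. Take $I,X,\mu$ as in (6) for $y$, with $v\in\mu(v)$ for all $v$. Let $W\subseteq P^*$ be a thin set of quiet vertices containing $u$, and write $B(z)=\{z\}\cup\{c_i(z):i\in I\}$. No member of $B(y)$ is tied to a member of $B(y)\cup\{u\}\cup\Sigma$. For members of $\Sigma$ this follows from the choice of $P$, and no vertex of a thin set is tied to itself. The remaining cases for $y$ follow from the choice of $I$ and our supposition. Those for $c_i(y)$ follow from the first two bullets of (4), since $c_i(y)$ is $\nu$-apart from every constant vertex. So there is a constant set $A\supseteq B(y)\cup\{u\}\cup\Sigma$ that contains no constant neighbour of a member of $B(y)$. We may assume that $W\subseteq A$.

Let $r=t+tm'$. A {\em block for $z$} is a set $B(z_1)\cup\cdots\cup B(z_r)\subseteq A$, where $z_1,\ldots,z_r\in X$ are pairwise $\mu$-apart and have a common neighbour in $W\cap N(z)$. We fix one such neighbour, the {\em head} of the block, and give the block the labels $\mu(z_1)\cup\cdots\cup\mu(z_r)$.

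Let $z$ be a constant neighbour of $u$, and let $C\subseteq A$ and $\Lambda$ be small constant sets. By rigidity, $B(y)$ is anticomplete to $C$ and $\mu(y)\cap\Lambda=\emptyset$. Since $u$ is tied to $y$, we can choose constant neighbours $z_1,\ldots,z_r$ of $u$ in turn, giving a block for $z$ that is anticomplete to $C$ and has no label in $\Lambda$. Because $K$ is elementary, such a block exists for all small $C\subseteq A$ and $\Lambda$. By \ref{family}, for every standard $N$ there are $N$ blocks for $z$, with disjoint label sets, such that each vertex of $A$ touches at most $t$ of them. This holds for all constant neighbours $z$ of $u$. Since $u$ is tied to $y$, it therefore holds for $z=y$.

Choose such blocks for $y$, and their heads, in $\cl y$, with $N$ large. The heads are harmless. Let $Z$ be a $(\Sigma,n)$-test for $y$; so $Z\subseteq A$. Discard the boundedly many blocks that are touched by a member of $Z$ or have a label in $\mu(y)$. Among the others, choose $t$ such that none is touched by the head of another. In each, discard the at most $tm'$ vertices $z_l$ for which some $c_i(z_l)$ is not $\nu$-apart from one of these $t$ heads. Now build a frame at each head, using disjoint sets of indices. By (4), (6) and the stability of $X$ and $W$, these frames together with $y$ form a frame rooted at $y$. Its body is anticomplete to $Z$, and only finitely many frames arise in this way, contrary to (5). This proves (8).

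\step{9}{For all standard $i,r$ there are a generic vertex $q$, a thin set $X\subseteq P^*$ containing $q$, a constant set $P'\ni p$, and a labelling $\mu$ pure at $p,q$, with the following property. Given at most $r$ pairwise $\mu$-apart vertices of $X$, and a set $Z\subseteq P'$ of at most $r$ vertices $\mu$-apart from them, there are pairwise anticomplete copies of $T_i$ rooted at the given vertices, with bodies anticomplete to $Z$.}
For $i=0$ this follows from (1). To prove it for $i+1$ and $r$, take $q,X,P',\mu$ for $i$ and $tr$. Shrinking $X$ and enlarging $\mu$, we may assume that they satisfy (6) for $q$. Let $k$ be standard and large. By (3) there are a thin set $Y\subseteq P'\cap P^*$ containing a live vertex, and constant functions $u_1,\ldots,u_k$, such that for every $y\in Y$, the vertices $u_1(y),\ldots,u_k(y)$ are quiet, pairwise $\mu$-apart neighbours of $y$ in $X$. By \ref{generic}, choose a generic $y\in Y$.

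If $y$ is tied to $t+m'$ of the vertices $u_l(y)$, we can replace them in turn by constant neighbours of $y$ in $X$, preserving $\mu$-apartness; and this contradicts (7). So, after discarding fewer than $t+m'$ indices, $y$ is tied to no $u_l(y)$. By (8), no $u_l(y)$ is tied to $y$, and so by \ref{stable} each is $y$-quiet as well as quiet. By \ref{compact} there is a labelling $\mu'$, pure at $p,y$, such that for $v$ near $y$, no vertex near $\{p,y\}$ that is $\mu'$-apart from $v$ is adjacent to any $u_l(v)$.

We claim that $y$ and $\mu'$, with sufficiently small sets, satisfy (9) for $i+1$. Take at most $r$ pairwise $\mu'$-apart vertices $v$ near $y$, and a set $Z$ of at most $r$ vertices near $p$ that are $\mu'$-apart from them. Let $Z'\subseteq P'$ consist of $Z$ and these vertices $v$. Since $k$ is large, we can greedily choose $t$ children $u_l(v)$ for each $v$, all $\mu$-apart from each other and from $Z'$. The only neighbour in $Z'$ of each child is its parent. The statement for $i$, applied to these children and $Z'$, completes the trees. This proves (9).

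\medskip
By (9), $G$ contains $T_t$, a contradiction. So there is a live $(j+1)$-cone for $(\Sigma,P,n)$. This completes the induction on $j$, and so proves \ref{strong}.\bbox

Finally we deduce our main theorem, which we restate:

\begin{thm}
For every forest $F$ there exists $c$ such that, for every integer $L\ge2$, every $F$-free graph $G$ with $\omega(G)\le2^L$ satisfies $\chi(G)\le2^{L^c}$.
\end{thm}
\Proof Apply \ref{strong} with $S=F$ and with $\lambda,\lambda^*$ empty. For every $L\ge2$ in $M$, every $F$-free graph in $M$ with clique number at most $2^L$ has small chromatic number. As we observed in section 3, this proves the theorem for the tree $F$, and completes the induction begun in section 1.\bbox

\end{document}
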